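\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lk}{{\rm Lk}}
\newcommand{\dlk}{{\rm Lk}_{\downarrow}}

\title{Every Hyperbolic Group Lies in the Fibre\\ of a Hyperbolic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every torsion-free hyperbolic group embeds in a group $K$ of type $F$ for which some extension $K\rtimes\ZZ$ is hyperbolic. We also prove the Bestvina--Brady theorem for hyperbolic groups: every finite flag complex $L$ gives a cubulated hyperbolic group with a map to $\ZZ$ whose kernel has the finiteness properties of the Bestvina--Brady group of $L$. Both results come from a hyperbolisation procedure in which all ascending and descending links are contractible.
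\end{abstract}

\section{Introduction}

Finiteness properties are the main way of detecting that a subgroup of a hyperbolic group is not hyperbolic. The first such subgroups that are finitely generated were found by Rips \cite{Rips}, and the first that are finitely presented by Brady \cite{Brady}.

\begin{definition}
A group is of {\em type $F$} if it has a finite classifying space. It is of {\em type $F_n$} if some classifying space has finitely many cells in dimensions up to $n$, and of {\em type $F_\infty$} if this holds for all $n$.
\end{definition}

\begin{definition}
Let $R$ be a non-zero commutative Noetherian ring. A group $K$ is of {\em type $FP_n(R)$} if $R$ has a projective resolution over $RK$ that is finitely generated in degrees up to $n$. It is of {\em type $FP(R)$} if there is one of finite length that is finitely generated in every degree.
\end{definition}

Kernels of type $F$ have been the hardest to find. Beyond free groups and surface groups, the first hyperbolic group $K\rtimes\ZZ$ with $K$ of type $F$ and not hyperbolic was obtained by Italiano, Martelli and Migliorini \cite{IMM} from a fibred hyperbolic $5$-manifold. Guo \cite{Guo} has since constructed fibred cusped $7$-manifolds. In arbitrarily large dimension, hyperbolic groups mapping onto $\ZZ$ with finitely generated kernel were built in \cite{LMSSW}, and with finitely presented kernel in \cite{IMN}. We show that the fibre $K$ can contain any hyperbolic group at all.

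\begin{thmA}
Every hyperbolic group $H$ is a retract of a hyperbolic group $G=K\rtimes\ZZ$ such that $H\leq K$ and $K$ is of type $F_\infty$. If $H$ has a finite classifying space of dimension $n$, then $K$ has a finite classifying space of dimension at most $n$.
\end{thmA}

The second sentence applies, for some $n$, to every torsion-free hyperbolic group. The bound on the dimension is optimal because $H\leq K$. We do not assume that $H$ is cubulated or residually finite; for instance, it may have property (T). Whenever $H$ is one-ended, $K$ is not hyperbolic. Theorem \ref{relative} gives a version for arbitrary groups of type $F$.

For right-angled Artin groups, Bestvina and Brady \cite{BB} showed that the finiteness properties of a kernel can be prescribed by an arbitrary finite flag complex. Kropholler \cite{Kro} reproduced two instances of this while lowering the rank of the abelian subgroups, and proposed doing the same in hyperbolic groups. Subgroups of type $F_{n-1}$ but not $F_n$ in hyperbolic groups were later found for $n=4$ in \cite{LMP}, and for all $n$ by Llosa Isenrich and Py \cite{LP} using complex hyperbolic lattices. We transfer the whole of the Bestvina--Brady theorem.

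\begin{thmB}
Let $L$ be a non-empty finite flag complex. There is a compact non-positively curved cube complex of dimension $\dim L+1$, with hyperbolic fundamental group $G_L$, and an epimorphism $G_L\to\ZZ$ whose kernel $K_L$ satisfies the following for all $n\geq1$ and all $R$.
\begin{enumerate}
\item $K_L$ is of type $FP_n(R)$ if and only if $\widetilde H_i(L;R)=0$ for all $i<n$.
\item $K_L$ is of type $FP(R)$ if and only if $L$ is $R$-acyclic.
\item $K_L$ is of type $F_n$ if and only if $L$ is $(n-1)$-connected.
\item $K_L$ is of type $F$ if and only if $L$ is contractible.
\end{enumerate}
\end{thmB}

Spheres and acyclic complexes give hyperbolic versions of the two theorems of \cite{Kro}. Moore spaces give, for each $n\geq3$ and each prime $p$, a subgroup of a hyperbolic group that is of type $F_{n-1}$ and $FP(\ZZ[1/p])$ but not $FP_n(\mathbb F_p)$.

The proofs rest on a sequence of cube complexes $B_0,B_1,\dots$ that we call blocks. The block $B_k$ contains a $k$-cube together with the blocks of its faces, has hyperbolic fundamental group, and has contractible ascending and descending links. Attaching a block to every cube of a complex makes the complex fibre. Working cell by cell in this way follows Kan--Thurston \cite{KT} and the hyperbolisation procedures of Gromov and Charney--Davis \cite{CD}, and our use of a cone follows relative hyperbolisation \cite{Bel}. The new ingredient is the construction of $B_k$ in Section \ref{sec:blocks}. It draws on two results from outside geometric group theory: the solution of the $F$-inverse cover problem by Auinger, Bitterlich and Otto \cite{ABO}, and Otto's finite groups without short coset cycles \cite{Otto}.

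It would be interesting to know which hyperbolic groups can replace the quotient $\ZZ$ in Theorem A.

\section{Preliminaries}

\subsection{Cube complexes}

Our cube complexes are finite dimensional, their cubes are embedded, and two cubes are either disjoint or meet in a common face. We write $\sigma\leq\tau$ if $\sigma$ is a face of $\tau$, allowing equality. The link $\lk(x,X)$ of a vertex is then a simplicial complex. We identify its vertices with the edges at $x$, and call two such edges {\em adjacent} if they span a square.

The complex is {\em non-positively curved} if all links are flag. In that case the universal cover of each component is CAT(0), and a connected subcomplex with full links lifts to convex subcomplexes \cite{BH}.

\begin{definition}
A {\em corner} is a pair of distinct non-adjacent edges at a vertex. An {\em empty square} is a $4$-cycle without diagonals in a link.
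\end{definition}

A connected non-positively curved complex without corners is a single cube. Indeed, each vertex lies in a unique maximal cube, and the two ends of an edge lie in the same one.

An {\em $n$-grid} in a CAT(0) cube complex consists of two sequences of $n$ pairwise disjoint hyperplanes, such that each term separates its two neighbours, and each term of one sequence crosses each term of the other.

\begin{thm}[See Genevois, \cite{Gen}, Theorem 3.1]\label{grid}
A finite dimensional CAT(0) cube complex is hyperbolic if and only if, for some $n$, it has no $n$-grid.
\end{thm}

We need the standard description of the bridge between two convex subcomplexes. Projection will mean nearest point projection in the $1$-skeleton.

\begin{lem}[See \cite{BHS}, Section 2]\label{bridge}
Let $U,U'$ be convex subcomplexes of a CAT(0) cube complex. There are a convex subcomplex $P\times Q$ and vertices $q,q'\in Q$ such that $P\times\{q\}$ is the projection of $U'$ to $U$, and $P\times\{q'\}$ is the projection of $U$ to $U'$. The hyperplanes crossing $P$ are those that cross both $U$ and $U'$. The hyperplanes crossing $Q$ are those that separate $U$ from $U'$.
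\end{lem}

\begin{thm}[Bestvina--Feighn, \cite{BF}; see \cite{Kap}]\label{comb}
Consider a finite graph of hyperbolic groups in which the edge groups are quasiconvex in the vertex groups. If all sufficiently long segments in the Bass--Serre tree have trivial pointwise stabiliser, then the fundamental group is hyperbolic.
\end{thm}

\subsection{Tight subcomplexes}

The following is a cubical form of a convexity condition used in \cite{JS}.

\begin{definition}
A subcomplex $U\subset X$ is {\em tight} if:
\begin{enumerate}
\item[(T1)] every cube of $X$ meets $U$ in a single face or not at all;
\item[(T2)] an edge adjacent to both edges of a corner of $U$ lies in $U$.
\end{enumerate}
\end{definition}

By (T1) the links of $U$ are full in those of $X$. Tightness is transitive, and it passes to components and to preimages in covers.

\begin{lem}\label{spread}
Let $U$ be a tight subcomplex and $P\times Q$ a convex subcomplex of a CAT(0) cube complex. If $U$ contains a corner of $P\times\{q\}$ at $(p,q)$, then $U$ contains $\{p\}\times Q$.
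\end{lem}
\begin{proof}
Let $e$ be an edge of $Q$ from $q$ to $q'$. The edge $\{p\}\times e$ is adjacent to both edges of the corner, so it lies in $U$ by (T2). By fullness $U$ contains the two squares that it spans with them, and so contains the parallel corner at $(p,q')$. Since $Q$ is connected, $U$ contains every vertex of $\{p\}\times Q$, and (T1) finishes the proof.
\end{proof}

\begin{lem}\label{hyp}
Let $X$ be connected and non-positively curved. Let $\mathcal U$ be a family of connected tight subcomplexes, of finitely many isomorphism types, whose universal covers are hyperbolic. If every empty square of $X$ lies in a member of $\mathcal U$, then $\widetilde X$ is hyperbolic.
\end{lem}
\begin{proof}
By Theorem \ref{grid} there is an $n\geq2$ such that no lift of a member of $\mathcal U$ has an $n$-grid. Suppose that $\widetilde X$ has one. Apply Lemma \ref{bridge} to the two outer half-spaces of the first sequence. We get a convex subcomplex $P\times Q$ such that the first sequence crosses $Q$ and the second crosses $P$.

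Neither factor is a cube, so there are corners at some $p\in P$ and some $q\in Q$. Together they form an empty square at $(p,q)$, which lies in a lift $U$ of a member of $\mathcal U$. By Lemma \ref{spread}, $U$ contains $\{p\}\times Q$ and $P\times\{q\}$. It therefore contains their convex hull $P\times Q$, and so has an $n$-grid. This is a contradiction.
\end{proof}

\begin{lem}\label{malnormal}
Let $U,U'$ be connected tight subcomplexes of a connected non-positively curved complex $X$. Suppose that $U=U'$, or that $U\cap U'$ is empty or a cube. If $\widetilde U\neq\widetilde U'$ are lifts of them to $\widetilde X$, then their stabilisers in $\pi_1(X)$ intersect trivially.
\end{lem}
\begin{proof}
Let $P\times Q$ be the bridge between the lifts, and suppose that $P$ is not a cube. Then $P$ has a corner, so $\widetilde U$ meets $\widetilde U'$ by Lemma \ref{spread}. Thus $U\neq U'$, and $P=\widetilde U\cap\widetilde U'$ is a lift of the cube $U\cap U'$, a contradiction. Hence the projection of $\widetilde U'$ to $\widetilde U$ is a cube. A deck transformation preserving both lifts fixes the centre of this cube, so it is trivial.
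\end{proof}

\subsection{Bestvina--Brady Morse theory}

\begin{definition}
A cube complex is {\em directed} if each $k$-cube is identified with $I^k=[0,1]^k$ in such a way that the coordinates of a face are obtained by deleting the constant coordinates and keeping the others in order.
\end{definition}

Isomorphisms of directed complexes are required to respect these identifications. Two cubes of the same dimension are thus canonically isomorphic.

The sum of the coordinates defines a map $X\to\RR/\ZZ$. A real-valued lift of it to a cover of $X$ is called a {\em height function}; it is a Morse function in the sense of \cite{BB}. Every cube has a top vertex and a bottom vertex. The {\em descending link} $\dlk(x,X)$ is the subcomplex of $\lk(x,X)$ given by the cubes with top vertex $x$. The {\em ascending link} is given by those with bottom vertex $x$.

\begin{definition}
A directed complex is {\em fibred} if all its ascending and descending links are contractible, and in particular non-empty.
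\end{definition}

\begin{thm}[Bestvina--Brady, \cite{BB}, Lemmas 2.3 and 2.5]\label{morse}
If $f\colon X'\to\RR$ is a height function on a cover of a fibred complex, then the inclusion $f^{-1}(1/2)\hookrightarrow X'$ is a homotopy equivalence.
\end{thm}

\section{Gluing copies of a cube complex}\label{sec:copies}

In this section we glue finitely many copies of a complex so that each top dimensional cube occurs in every position allowed by its colour, and no new empty squares appear.

\begin{prop}\label{copies}
Let $X$ be a finite, non-positively curved, directed complex of dimension $k$, not necessarily connected, whose $k$-cubes are coloured black and white. There is a complex $Y$ with the same properties that is the union of finitely many subcomplexes $Y_g$, each with a colour preserving isomorphism $\iota_g\colon X\to Y_g$, such that the following hold.
\begin{enumerate}
\item If $g\neq h$, then $Y_g\cap Y_h$ is empty or a cube.
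\item If $r\subset X$ and $c\subset Y$ are $k$-cubes of the same colour, then $\iota_g(r)=c$ for some $g$.
\item Each $Y_g$ is tight, and every empty square of $Y$ lies in some $Y_g$.
\end{enumerate}
\end{prop}

We first obtain (1) and (2), ignoring curvature, and then unwrap the short cycles in the links.

\subsection{Controlling the overlaps}

An inverse monoid is {\em $F$-inverse} if each fibre of the map to its largest group quotient has a greatest element in the natural partial order. For a monoid of partial bijections this order is restriction.

\begin{thm}[Auinger--Bitterlich--Otto, \cite{ABO}]\label{abo}
Every finite inverse monoid is a homomorphic image of a finite $F$-inverse monoid.
\end{thm}

\begin{lem}\label{overlap}
There is a finite directed complex $Y'$ with coloured $k$-cubes that is a union of copies $X_s$ of $X$, indexed by a finite set $\Sigma$, satisfying (1) and (2).
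\end{lem}
\begin{proof}
Consider the following partial bijections of the set of cubes of $X$: the identity, the empty map, and the canonical maps from the faces of $\sigma$ to the faces of $\tau$. Here $\sigma$ and $\tau$ have the same dimension, and the same colour if this dimension is $k$. Since two cubes meet in a face, these maps form an inverse monoid $M$.

Take a finite $F$-inverse monoid mapping onto $M$, and let $\Lambda$ be its largest group quotient. For $g\in\Lambda$ let $m_g\in M$ be the image of the greatest element over $g$. Homomorphisms preserve the natural order, so
$$m_1={\rm id},\qquad m_{g^{-1}}=m_g^{-1},\qquad m_gm_h\subset m_{gh},$$
and each element of $M$ is a restriction of some $m_g$.

These identities say that $\Lambda$ acts partially on $X$, and we take the usual globalisation. Put $(g,\sigma)\sim(h,\tau)$ if $m_{h^{-1}g}(\sigma)=\tau$. This is an equivalence relation on the cubes of $\Lambda\times X$ that respects faces, coordinates and colours. Let $Y'$ be the quotient. Each $\{g\}\times X$ embeds in $Y'$. The embeddings for $g$ and $h$ coincide if $m_{h^{-1}g}={\rm id}$, and otherwise their images meet in a cube or not at all. Discarding repetitions gives (1).

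For (2), let $c$ be the class of $(g,\sigma)$ and choose $u$ with $m_u(\sigma)=r$. Then $(g,\sigma)\sim(gu^{-1},r)$.
\end{proof}

\subsection{Finite groups without short coset cycles}

Let $E$ be a finite set and $\Phi=\langle E\mid e^2=1 \text{ for } e\in E\rangle$. For a quotient $\Gamma$ of $\Phi$ and $\alpha\subset E$, let $\Gamma_\alpha$ be the subgroup generated by $\alpha$. In this section a {\em coset} is a set $g\Gamma_\alpha$. The next lemma and its method of proof are due to Otto \cite{Otto}. We include the argument in the form that we need.

\begin{lem}\label{otto}
Every map from $\Phi$ onto a finite group factors through a finite quotient $\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma_\alpha\cap\Gamma_\beta=\Gamma_{\alpha\cap\beta}$ for all $\alpha,\beta\subset E$.
\item[(b)] Pairwise intersecting cosets have a common element.
\item[(c)] If cosets $C_1,\dots,C_4$ satisfy $C_i\cap C_{i+1}\neq\emptyset$ for all $i$ modulo $4$, then $C_1$ meets $C_3$ or $C_2$ meets $C_4$.
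\end{enumerate}
\end{lem}
\begin{proof}
A {\em chain} in a finite quotient $\Gamma$ consists of cosets $C_i$ of $\Gamma_{\alpha_i}$, for $1\leq i\leq n\leq4$, and cosets $D_i\subset C_i\cap C_{i+1}$ of $\Gamma_{\alpha_i\cap\alpha_{i+1}}$, for $i<n$, such that $D_{i-1}\cap D_i=\emptyset$. Its {\em rank} is $\max|\alpha_i|$. We regard it as the set obtained from the disjoint union of the $C_i$ by identifying the two copies of each $D_i$. A point lies in one piece $C_i$ or in two consecutive pieces.

The group $\Phi$ acts on a chain. A generator $e$ multiplies a point on the right if the point lies in a piece with $e\in\alpha_i$, and fixes it otherwise. We say that $\Gamma$ acts on the chain if this action factors through $\Gamma$.

If $\Gamma$ acts on its chains of rank at most $m$, then (a) holds when $|\alpha|,|\beta|\leq m$. To see this, glue $\Gamma_\alpha$ to $\Gamma_\beta$ along $\Gamma_{\alpha\cap\beta}$. An element $g\in\Gamma_\alpha\cap\Gamma_\beta$ sends the point $1$ to the copy of $g$ in each of the two pieces, so these copies are identified.

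Let $\Gamma^0$ be the given finite group. Let $\Gamma^{m+1}$ be the permutation group induced by $\Phi$ on the disjoint union of $\Gamma^m$ and all chains of rank at most $m$ in $\Gamma^m$. We claim that
$$\Gamma^{m+1}_\beta\to\Gamma^m_\beta\text{ is injective whenever }|\beta|\leq m.$$
The claim implies that a chain of rank at most $m$ in $\Gamma^{m+1}$ maps isomorphically to one in $\Gamma^m$, and so that $\Gamma^{m+1}$ acts on it.

The case $m=0$ is trivial. Let $m\geq1$ and write $\Gamma=\Gamma^m$. By induction $\Gamma$ acts on its chains of rank at most $m-1$. Hence (a) holds for any two subsets of a set of size at most $m$, since either both are proper or one contains the other. Let $O$ be a $\Phi_\beta$-orbit in a chain of rank at most $m$. We must show that $\Gamma_\beta$ acts on $O$.

A coset of $\Gamma_{\beta\cap\alpha_i}$ in $C_i$ meets $D_i$ in at most one coset of $\Gamma_{\beta\cap\alpha_i\cap\alpha_{i+1}}$, and this lies in a single coset of $\Gamma_{\beta\cap\alpha_{i+1}}$ in $C_{i+1}$. The same holds at $D_{i-1}$. So $O$ is itself a chain, with pieces $C_i'$ of type $\beta\cap\alpha_i$ for $i$ in some interval. If its rank is at most $m-1$, we are done. Otherwise $\beta\subset\alpha_i$ for one of these $i$. Then $C'_{i+1}$, if it occurs, equals $C_i'\cap D_i$, and so misses $D_{i+1}$. The same applies to $C'_{i-1}$. Thus $O=C_i'$ is a coset of $\Gamma_\beta$, and the claim is proved.

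Now take $\Gamma=\Gamma^{|E|+1}$. It acts on all its chains, so (a) holds, and non-empty intersections of cosets are cosets. Suppose that $C_1,\dots,C_n$ violate (b) with $n=3$, or (c) with $n=4$. They form a chain with $D_i=C_i\cap C_{i+1}$. Choose $g\in C_1\cap C_n$, and a word that leads from $g$ through $C_1,\dots,C_n$ in turn and back to $g$. This word is trivial in $\Gamma$, yet it moves the copy of $g$ in $C_1$ to the distinct copy in $C_n$. This proves (c), and (b) for three cosets. The general case of (b) follows by induction, replacing two of the cosets by their intersection.
\end{proof}

\subsection{Unwrapping the links}

\begin{proof}[Proof of Proposition \ref{copies}]
Let $Y'=\bigcup_{s\in\Sigma}X_s$ be given by Lemma \ref{overlap}. Let $E$ be the set of two element subsets of $\Sigma$, acting on $\Sigma$ on the right by transpositions. Apply Lemma \ref{otto} to this action to get $\Gamma$. Fix $s_0\in\Sigma$ and put $s(g)=s_0g$ for $g\in\Gamma$.

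For a cube $\sigma$ of $Y'$, let $\Sigma(\sigma)=\{s:\sigma\subset X_s\}$, and let $E(\sigma)$ be the set of pairs contained in $\Sigma(\sigma)$. The group $\Gamma_{E(\sigma)}$ preserves $\Sigma(\sigma)$ and is transitive on it. Define the cubes of $Y$ to be the pairs
$$(\sigma,\,g\Gamma_{E(\sigma)})\qquad\text{with }\sigma\subset X_{s(g)}.$$
The faces of such a cube are the pairs $(\tau,g\Gamma_{E(\tau)})$ with $\tau\leq\sigma$. They are well defined because $E(\sigma)\subset E(\tau)$. Coordinates and colours are taken from $Y'$. Fixing $g$ gives a subcomplex $Y_g\cong X_{s(g)}$, and a cube $(\sigma,C)$ lies in $Y_g$ exactly when $g\in C$. As $g$ runs through $C$, $s(g)$ runs through all of $\Sigma(\sigma)$. So (2) follows from the same property of $Y'$.

Let $g\neq h$. By (a) there is a least $J\subset E$ with $g^{-1}h\in\Gamma_J$, and $J\neq\emptyset$. The cube of $Y_g$ over $\sigma$ lies in $Y_h$ if and only if $J\subset E(\sigma)$. Therefore
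$$Y_g\cap Y_h\;\cong\; X_{s(g)}\cap\bigcap_{\{s,s'\}\in J}(X_s\cap X_{s'}).$$
At least two distinct copies occur on the right, so this is an intersection of cubes of $X_{s(g)}$, or is empty. This proves (1). It follows that each $Y_g$ satisfies (T1), and that two cubes of $Y$ meet in a common face if they meet at all.

It remains to study a link. Each edge $y$ of $Y$ has a coset $C_y=\{g:y\subset Y_g\}$, and the cosets of adjacent edges intersect. By (b), pairwise adjacent edges lie in a common $Y_g$. The link in $Y_g$ is full and flag, so they span a cube. Thus $Y$ is non-positively curved.

Suppose that $y$ is adjacent to both edges of a corner of $Y_g$. The three cosets intersect pairwise, so the three edges lie in some $Y_h$. A cube has no corners, so $h=g$ by (1). This proves (T2). Finally, by (c), two opposite edges of an empty square lie in a common $Y_g$, and by (T2) so do the other two.
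\end{proof}

\section{Fibred hyperbolisation}\label{sec:blocks}

We define complexes $S_k\subset B_k$ and an operation on directed complexes by simultaneous induction. Suppose that $S_j\subset B_j$ have been defined for $j<k$. Let $Z$ be a directed complex and $Z_0$ a subcomplex of dimension less than $k$. Form $Z[Z_0]$ by working through the cubes of $Z_0$ in order of dimension. A $j$-cube $\tau$, together with what has been attached to its proper faces, is a copy $S_\tau$ of $S_j$, and we attach a copy $B_\tau$ of $B_j$ along it. Then put
$$S_k=I^k[\partial I^k].$$
In particular, $S_0$ is a point. We abbreviate $Z[Z]$ to $\mathcal H(Z)$.

\begin{definition}
A {\em $k$-block} is a finite, connected, non-positively curved, fibred complex $B_k$ of dimension $k+1$ that has hyperbolic fundamental group and contains $S_k$ as a tight subcomplex.
\end{definition}

The rest of this section proves the following.

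\begin{thm}\label{blocks}
There is a sequence of blocks $B_0,B_1,B_2,\dots$.
\end{thm}

For $B_0$ take a directed cycle of length $3$. Then $S_1$ is an edge with a circle attached at each end. The reader may find it helpful to keep this case in mind; it produces a free-by-cyclic group $\pi_1(B_1)$.

\subsection{Attaching blocks}

Assume that the blocks used to form $Z[Z_0]$ exist. For a cube $\rho$ of $Z$, let $\rho^+$ be the union of $\rho$ with the blocks $B_\tau$ such that $\tau\leq\rho$ and $\tau\subset Z_0$. If $\rho\subset Z_0$, then $\rho^+=B_\rho$.

\begin{lem}\label{attach}
If $Z$ is non-positively curved, then so is $Z[Z_0]$, and the subcomplexes $Z$ and $\rho^+$ are tight in it. If in addition $Z$ is connected with hyperbolic universal cover, then so is $Z[Z_0]$.
\end{lem}
\begin{proof}
Call the cubes of $Z$ {\em old} and the others {\em new}. A new cube lies in $B_\tau$ and not in $S_\tau$ for a unique $\tau$, which we call its {\em carrier}. An old cube is its own carrier. A cube lies in $\rho^+$ exactly when its carrier is a face of $\rho$.

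Let $U$ be $Z$ or $\rho^+$. Condition (T1) is clear for old cubes. If $\sigma\not\subset U$ is new with carrier $\tau$, then $\sigma\cap U\subset\sigma\cap S_\tau$. The latter is empty or a proper face of $\sigma$, so (T1) follows by induction on $\dim\sigma$. Since every cube lies in $Z$ or in a block, it also follows that two cubes meet in a common face if they meet at all.

Two adjacent edges, at least one of them new, span a new square. If $\tau$ is its carrier, then by fullness the two edges are not both in $S_\tau$. So we have:
\begin{itemize}
\item[$(*)$] one of the two edges is new with carrier $\tau$, and the square lies in $B_\tau$.
\end{itemize}

For (T2), let $y\not\subset U$ be adjacent to both edges $y_1,y_2$ of a corner of $U$. Suppose first that $y$ is new, with carrier $\tau$. If $y_i$ is new, then the block of its carrier lies in $U$ and so does not contain $y$. Hence $(*)$ shows that $y_1$ and $y_2$ lie in $S_\tau$ and are adjacent to $y$ in $B_\tau$. This contradicts the tightness of $S_\tau$ in $B_\tau$. Suppose next that $y$ is old, so that $U=\rho^+$. If some $y_i$ were new, then $(*)$ would put $y$ in $U$. So $y_1$ and $y_2$ are edges of the cube $\rho$, which has no corners. This proves (T2).

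Now take a set of pairwise adjacent edges, or an empty square. If all its edges are old, then it lies in $Z$. Otherwise choose a new edge $y$ in it whose carrier $\tau$ is maximal among those of its new edges. By $(*)$, its edges adjacent to $y$ lie in $B_\tau$. In the case of an empty square, (T2) shows that the fourth edge does too. So the links are flag, and every empty square lies in $Z$ or in a block. Lemma \ref{hyp} gives the last statement.
\end{proof}

\begin{lem}\label{fibred}
If $Z$ is locally finite, then $\mathcal H(Z)$ is fibred.
\end{lem}
\begin{proof}
A vertex $x$ with carrier $\sigma$ lies in $B_\tau$ exactly when $\tau\geq\sigma$. Its descending link is the union of the finitely many contractible complexes $\dlk(x,B_\tau)$ with $\tau\geq\sigma$. This family is closed under intersection, because $B_\tau\cap B_{\tau'}=B_{\tau\cap\tau'}$. The union is therefore contractible by the nerve theorem. The same argument applies to ascending links.
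\end{proof}

\subsection{The complex $B_k$}

Let $k\geq1$ and assume that $B_0,\dots,B_{k-1}$ exist. By Lemma \ref{attach}, the $k$-dimensional complex $S_k$ is connected and non-positively curved, with hyperbolic fundamental group. We call $I^k$ its {\em central cube}. The construction has three steps.

\begin{enumerate}
\item Let $X$ be the disjoint union of three copies of $S_k$. In the first, colour the central cube black and all other $k$-cubes white. In the second, do the opposite. Colour the third arbitrarily. Apply Proposition \ref{copies}. Let $T_*$ be the image of the third component under some $\iota_g$, and let $Y$ be the component of the resulting complex that contains $T_*$.

For each $k$-cube $c$ of $Y$, use part (2) of the proposition to choose an image $T_c$ of the first or second component whose central cube is $c$. Thus $T_c\cong S_k$, and {\em all other $k$-cubes of $T_c$ have the colour opposite to that of $c$}.

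\item Let $A=Y[Y^{(k-1)}]$. Each $k$-cube $c$ of $Y$ is now also the central cube of a second copy of $S_k$, namely $S_c=c^+$.

\item For each $k$-cube $c$ of $Y$, take a cylinder $S_k\times[0,3]$, divided into three layers and directed with the interval as the last coordinate. Attach its ends to $A$ by the given isomorphisms, as follows.
\begin{center}
\begin{tabular}{c|c|c}
Colour of $c$ & Top end $S_k\times\{3\}$ & Bottom end $S_k\times\{0\}$\\ \hline
black & $S_c$ & $T_c$\\
white & $T_c$ & $S_c$
\end{tabular}
\end{center}
\end{enumerate}

The result is $B_k$, and its distinguished copy of $S_k$ is $T_*$. It is a finite, connected, directed complex of dimension $k+1$. The three layers ensure that any two cubes that meet do so in a common face.

\begin{lem}\label{Bhyp}
The complex $B_k$ is non-positively curved, $T_*$ is tight in it, and $\pi_1(B_k)$ is hyperbolic.
\end{lem}
\begin{proof}
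The group $\pi_1(Y)$ is hyperbolic by Proposition \ref{copies} and Lemma \ref{hyp}. By Lemma \ref{attach}, $A$ is non-positively curved, $\pi_1(A)$ is hyperbolic, and all of $S_c$, $T_c$ and $T_*$ are tight in $A$.

Two of the complexes $T_c,T_*$ with different subscripts are either different components of one $Y_g$, or components of two different ones. So they meet in a cube or not at all. Moreover $S_c\cap Y=c$, so by (T1) each of them also meets each $S_c$ in a cube or not at all.

The link in $B_k$ of a vertex $x\in A$ is obtained from $\lk(x,A)$ by attaching a cone on the full subcomplex $\lk(x,U)$, for each cylinder end $U$ containing $x$. The other links are suspensions of links of $S_k$. All of these are flag.

A cube of a cylinder meets $A$ in a face or not at all, so $T_*$ satisfies (T1) in $B_k$. If the apex of one of the cones were adjacent to both edges of a corner of $T_*$, then this corner would lie in the cube $T_*\cap U$. So (T2) holds as well.

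Finally, $B_k$ is a graph of spaces with vertex space $A$, and its edge groups are quasiconvex in $\pi_1(A)$. Consider a segment of length $3$ in the Bass--Serre tree. At one of its two endpoints, the middle edge corresponds to a lift of some $T_c$. The other edge of the segment at that vertex corresponds to a different lift of a cylinder end. By Lemma \ref{malnormal} the segment has trivial pointwise stabiliser, so Theorem \ref{comb} applies.
\end{proof}

\subsection{Ascending and descending links of $B_k$}

\begin{lem}\label{Bfib}
The complex $B_k$ is fibred.
\end{lem}
\begin{proof}
The complex $S_k$ is obtained from the fibred complex $\mathcal H(\partial I^k)$ by adding the central cube. So its descending links are contractible, except at the top vertex of the central cube. There the descending link is a contractible complex with one more $(k-1)$-simplex attached along its boundary.

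At a vertex of $B_k$ outside $A$ the descending link is a cone. Let $x$ be a vertex of $A$, and let $\mathcal C$ be the set of $k$-cubes of $Y$ with top vertex $x$. Each $c\in\mathcal C$ gives a $(k-1)$-simplex $\delta_c$ of the link, and
$$\dlk(x,A)=D\cup\bigcup_{c\in\mathcal C}\delta_c,\qquad\text{where } D=\dlk\big(x,\mathcal H(Y^{(k-1)})\big).$$
By Lemma \ref{fibred}, $D$ is contractible. Write $U_c$ for the top end of the cylinder of $c$. The complex $\dlk(x,B_k)$ is obtained from $\dlk(x,A)$ by adding the cone $N_c$ on $\dlk(x,U_c)$, for each $c$ with $x\in U_c$.

If $c\in\mathcal C$, then $\dlk(x,U_c)=D_c\cup\delta_c$, where $D_c$ is contractible and contains the boundary of $\delta_c$ but not $\delta_c$ itself. We start from $D$ and add the cones in the following order.
\begin{enumerate}
\item Add $N_c$ for each black $c\in\mathcal C$. Here $U_c=S_c$, so $D_c\subset D$. The cone $N_c$ meets what has been built so far in exactly $D_c$.
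\item Add $N_c$ for each white $c\in\mathcal C$. Here $U_c=T_c$, whose other $k$-cubes are black. So $D_c$ lies in the union of $D$ and the simplices $\delta_b$ with $b$ black, all of which are already present. The simplex $\delta_c$ lies in no earlier cone. Again $N_c$ meets what has been built in exactly $D_c$.
\item All of $\dlk(x,A)$ is now present. Add the cones $N_c$ with $c\notin\mathcal C$, whose bases are contractible.
\end{enumerate}
Each step attaches a contractible complex along a contractible subcomplex, so $\dlk(x,B_k)$ is contractible. For ascending links, use bottom vertices and bottom ends, and exchange the two colours.
\end{proof}

Lemmas \ref{Bhyp} and \ref{Bfib} show that $B_k$ is a $k$-block. This proves Theorem \ref{blocks}.

\section{Kernels with prescribed finiteness properties}

\subsection{The complex $\mathcal P(L)$}

Let $L$ be a non-empty, locally finite, finite dimensional flag complex, with the vertices of each simplex ordered compatibly with its faces. Let
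$$C(L)=\bigcup_{\sigma\subset L}[0,1]^\sigma\subset\RR^{L^{(0)}}$$
be the cubical cone on $L$, directed by its coordinates. Let $Z(L)$ be the union of the cubes that do not contain the origin $o$. Radial projection identifies $Z(L)$ with $L$, and $C(L)$ is the cone on $Z(L)$.

The link of $o$ is $L$. The link of the vertex with support $\sigma$ is the join of a simplex with the link of $\sigma$ in $L$. These are flag, so $C(L)$ is CAT(0). It is hyperbolic because it is bounded. Put
$$\mathcal P(L)=C(L)[Z(L)]=C(L)\cup_{Z(L)}\mathcal H(Z(L)).$$
Lemmas \ref{attach} and \ref{fibred} give the following.

\begin{prop}\label{PL}
The complex $\mathcal P(L)$ is connected and non-positively curved, of dimension $\dim L+1$, and its universal cover $W$ is hyperbolic. The subcomplex $\mathcal H(Z(L))$ is fibred.\qed
\end{prop}

We call the lifts of $o$ {\em cone points}. We fix one of them, $\tilde o\in W$, and the height function $f\colon W\to\RR$ with $f(\tilde o)=0$.

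\subsection{Proof of Theorem B}

Let $L$ be finite and $G_L=\pi_1(\mathcal P(L))$, which is hyperbolic by Proposition \ref{PL}. There is a homomorphism $\phi\colon G_L\to\ZZ$ with $f(gx)=f(x)+\phi(g)$. It is non-zero on the circles $B_0$, so its image is infinite cyclic. Let $K_L=\ker\phi$.

The function $f$ descends to a proper function on the classifying space $W/K_L$. This space is the union of a cover $X'$ of $\mathcal H(Z(L))$ with copies of $C(L)$, attached along disjoint copies $Z_i$ of $Z(L)$ for $i\in\ZZ$. By Theorem \ref{morse}, $X'$ is homotopy equivalent to its level set $F$, which is a finite complex. Hence
\begin{equation}\label{model}
W/K_L\;\simeq\;F\cup\bigcup_{i\in\ZZ}{\rm Cone}(L),
\end{equation}
with the cones attached by cellular maps $L\to F$.

\medskip\noindent{\it Parts (1) and (2).} For $j\geq1$ there is an exact sequence
$$H_j(K_L;R)\to\bigoplus_{i\in\ZZ}\widetilde H_{j-1}(L;R)\to H_{j-1}(F;R).$$
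If $K_L$ is of type $FP_n(R)$ and $j\leq n$, then the outer terms are finitely generated. Since $R$ is Noetherian, so is the middle term, and hence $\widetilde H_{j-1}(L;R)=0$. This gives the forward implications.

For the converses, the cellular chains of the universal cover of the right side of \eqref{model} form a free resolution $C_*$ of $R$ over $RK_L$. The cells over $F$ span a finitely generated subcomplex $C'_*$. The quotient $C_*/C'_*$ is a direct sum of copies of $RK_L\otimes_R\widetilde C_{*-1}(L;R)$, where $\widetilde C_*$ denotes augmented chains.

If $\widetilde H_i(L;R)=0$ for $i<n$, then this quotient is chain homotopy equivalent to a complex of projective modules that vanishes in degrees up to $n$. Since $C_*$ is the mapping cone of a map from the shifted quotient to $C'_*$, it is equivalent to a projective resolution that agrees with $C'_*$ in degrees up to $n$. So $K_L$ is of type $FP_n(R)$. If $L$ is $R$-acyclic, then $C'_*$ is itself a resolution, and $K_L$ is of type $FP(R)$.

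\medskip\noindent{\it Part (3).} Type $F_1$ is the same as $FP_1(\ZZ)$. For $n\geq2$, type $F_n$ is the same as $FP_n(\ZZ)$ together with finite presentability. By (1) and the Hurewicz theorem, it is enough to show for connected $L$ that $K_L$ is finitely presented exactly when $L$ is simply connected.

Here $X'$ is connected, and $K_L$ is the quotient of the finitely presented group $\pi_1(X')$ by the normal closure of the images of the groups $\pi_1(Z_i)$. If $L$ is simply connected, then $K_L=\pi_1(X')$.

If $K_L$ is finitely presented, then finitely many of the $Z_i$ suffice to generate this normal closure. Let $Z_j$ be another one. Every loop in $Z_j$ bounds a disc in $W/K_L$ that misses the cone point over $Z_j$. Lift the disc to $W$ and project it along geodesics to the link of the corresponding cone point. This link is $L$, and the projection restricts to a homeomorphism on the lift of $Z_j$. So the loop is null-homotopic in $Z_j$, and $L$ is simply connected.

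\medskip\noindent{\it Part (4).} If $L$ is contractible, then $F$ is a classifying space for $K_L$ by \eqref{model}. The converse follows from (3).\qed

\section{Fibres containing a given group}

We now apply the same construction to a contractible complex with a group action. We use Bowditch's definition of relative hyperbolicity \cite{Bow}. A graph is {\em fine} if each edge lies in only finitely many embedded cycles of each length. A group that acts on a connected fine hyperbolic graph, with finite edge stabilisers and finitely many orbits of edges, is hyperbolic relative to its infinite vertex stabilisers.

\begin{thm}\label{relative}
Let $H$ act properly and cocompactly on a contractible simplicial complex $L$ of dimension $n$. Then $H$ is a retract of a group $G=K\rtimes\ZZ$ that is hyperbolic relative to $H$, such that $H\leq K$ and $K$ acts properly and cocompactly on a contractible complex of dimension at most $n$. If $H$ is torsion-free, then this action is free.
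\end{thm}
\begin{proof}
After barycentric subdivision, $L$ is flag and the vertices of its simplices are ordered in an $H$-invariant way. Then $H$ acts on the directed complex $C(L)$. The action extends to $\mathcal P(L)$, with $h$ carrying $B_\tau$ to $B_{h\tau}$ by the identity of the block. It is cocompact and fixes $o$, and every other cube has finite stabiliser.

Consequently $G=\pi_1(\mathcal P(L),o)\rtimes H$ acts cocompactly on $W$. The stabiliser of $\tilde o$ is $H$, and every cube that is not a cone point has stabiliser isomorphic to a finite subgroup of $H$. By construction $G$ retracts onto $H$.

There is again a non-zero homomorphism $\phi\colon G\to\ZZ$ with $f(gx)=f(x)+\phi(g)$. Let $K$ be its kernel. Then $G=K\rtimes\ZZ$, and $H\leq K$ because $H$ fixes a point.

Let $W^\circ\subset W$ be the preimage of $\mathcal H(Z(L))$. It is locally finite, and $G$ acts on it properly and cocompactly. The contractible complex $W$ is obtained from $W^\circ$ by coning off copies of the contractible complex $Z(L)$. So $W^\circ$ is contractible, and by Theorem \ref{morse} so is $W^\circ\cap f^{-1}(1/2)$. This level set has dimension at most $n$, and $K$ acts on it properly and cocompactly. The action is free if $H$ is torsion-free.

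The graph $W^{(1)}$ is hyperbolic by Proposition \ref{PL}, so it remains to prove that it is fine. Suppose that an embedded cycle of length $\ell$ passes through $u,\tilde o,u'$ in succession, and let $C$ be the lift of $C(L)$ containing $\tilde o$. All neighbours of $\tilde o$ lie in $C$, so no other vertex projects to $\tilde o$ under the projection to $C$. The rest of the cycle therefore projects to a path of length at most $\ell$ from $u$ to $u'$ in the locally finite complex $Z(L)$. Given $u$, there are thus finitely many possibilities for $u'$. Every vertex that is not a cone point has finite valence. So when we trace a cycle of length $\ell$ from a given edge, there are finitely many choices at each step.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem \ref{relative} to a contractible Rips complex for $H$. If $H$ has a finite classifying space of dimension $n$, we may take it to be simplicial and use its universal cover instead. A group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Osin}, so $G$ is hyperbolic. A group acting properly and cocompactly on a contractible complex is of type $F_\infty$, and if the action is free then the quotient is a finite classifying space.
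\end{proof}

We end with two consequences of the fact that $K$ has infinitely many orbits of cone points. The second is a hyperbolic version of the examples of Leary and Nucinkis \cite{LN}, and uses their idea.

\begin{cor}
If the hyperbolic group $H$ is one-ended, then the group $K$ constructed above is not hyperbolic.
\end{cor}
\begin{proof}
The fixed set of $H$ in $W$ is convex, and points other than cone points have finite stabilisers. So $H$ fixes only $\tilde o$. It follows that the stabilisers of cone points at different heights are not conjugate in $K$. However, a hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given one-ended finitely presented group \cite{Del}.
\end{proof}

\begin{cor}
There is a hyperbolic group with a normal subgroup that is virtually of type $F$ and has infinitely many conjugacy classes of finite subgroups.
\end{cor}
\begin{proof}
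The alternating group $H=A_5$ acts on a finite contractible complex $L$ with no global fixed point \cite{FR}. In Theorem \ref{relative}, the groups $G$ and $K$ then contain $G_L$ and $K_L$ with finite index. So $G$ is hyperbolic, and $K$ is virtually of type $F$ by Theorem B. Since $H$ fixes no point in the link of $\tilde o$, it fixes no other point of $W$. As before, the stabilisers of cone points at different heights are not conjugate in $K$.
\end{proof}

\end{document}
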